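\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\BK}{\mathbb K}
\newcommand{\BL}{\mathbb L}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathfrak B}
\newcommand{\CC}{\mathfrak C}
\newcommand{\D}{\mathfrak D}
\newcommand{\E}{\mathfrak E}
\newcommand{\G}{\mathfrak G}
\newcommand{\I}{\mathfrak I}
\newcommand{\J}{\mathfrak J}
\newcommand{\LL}{\mathfrak L}
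\newcommand{\Q}{\mathfrak Q}
\newcommand{\T}{\mathfrak T}
\newcommand{\Mul}{\mathcal M}
\newcommand{\Mat}{\mathsf M}
\newcommand{\Ot}{\mathcal O_2}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\csa}{$C^*$-al\-ge\-bra}
\newcommand{\cssa}{$C^*$-sub\-al\-ge\-bra}
\newcommand{\shom}{$*$-homo\-mor\-phism}
\newcommand{\spu}{$\sigma_p$-unital}

\title[Semiprojective $C^*$-algebras]{Hereditary $C^*$-subalgebras and extensions of semiprojective $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{semiprojectivity, hereditary $C^*$-subalgebras, extensions}
\subjclass[2020]{Primary: 46L05. Secondary: 46L35, 46L80}

\begin{document}

\begin{abstract}
We prove that semiprojectivity passes from a nuclear \csa{} to all of its unital corners, and that it is preserved by absorbing extensions with nuclear quotient. We also prove that a nuclear semiprojective \csa{} either has finitely many ideals or has a subquotient Morita equivalent to $C([0,1])$. This leads to a characterization of semiprojectivity for all separable nuclear \csa{}s that have no such subquotient and whose simple subquotients are purely infinite or quasidiagonal. Given the UCT for simple subquotients, it covers all nuclear $\mathcal Z$-stable \csa{}s, and all \csa{}s of finite nuclear dimension that have real rank zero or finitely many ideals.
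\end{abstract}

\maketitle

\section{Introduction}

Semiprojective \csa{}s were defined by B.~Blackadar in~\cite{Bla85} as noncommutative counterparts of absolute neighbourhood retracts. Their defining relations survive small perturbations, which makes them a basic tool in classification and in the study of inductive limits. It is, however, hard to decide whether a given \csa{} is semiprojective. The answer is known for commutative \csa{}s~\cite{ST12} and for subhomogeneous ones~\cite{End16}. For UCT Kirchberg algebras, Blackadar conjectured in~\cite{Bla04} that finitely generated $K$-theory is the only requirement. This was confirmed by Enders~\cite{End15}, after partial results by Szyma\'nski~\cite{Szy02} and Spielberg~\cite{Spi09}.

For \csa{}s in which finite and infinite parts interact, the strongest known results come from graphs. Eilers and Katsura proved in~\cite{EK17} that a unital graph \csa{} is semiprojective exactly when none of its gauge-invariant subquotients is Morita equivalent to one of the unitizations $\BK^\dagger$ and $(C(S^1)\otimes\BK)^\dagger$. Arklint, Gabe and Ruiz~\cite{AGR20} carried this criterion over to the \csa{}s that are Morita equivalent to a unital graph \csa{} and have a countable approximate unit of projections. It is unexpected that subquotients should decide the matter. Semiprojectivity passes neither to ideals nor to quotients, and Blackadar's conjectures that it passes to split extensions with quotient $\C$ and to nonunital full corners were both refuted in~\cite{EK17}.

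Our aim is to show that this behaviour comes from nuclearity and does not depend on graphs. We prove three general results. First, if $\A$ is nuclear and semiprojective, then so is $p\A p$ for every projection $p$ in $\A$; see Theorem~\ref{t:corners}. This was known when $p$ is full~\cite{Bla85} and when $\A$ is a unital graph \csa{}~\cite{EK17}. Second, such an $\A$ has only finitely many ideals, unless it has a subquotient Morita equivalent to $C([0,1])$; see Theorem~\ref{t:finite}. Third, an absorbing extension is semiprojective as soon as its ideal is semiprojective and its quotient is nuclear and semiprojective; see Theorem~\ref{t:extensions}. So for absorbing extensions, Blackadar's conjecture holds with any nuclear semiprojective \csa{} in place of $\C$.

These results and their proofs lead to our main result, Theorem~\ref{t:main}. Let $\A$ be separable and nuclear with no subquotient Morita equivalent to $C([0,1])$, and assume that each simple subquotient of $\A$ is purely infinite or quasidiagonal. Then $\A$ is semiprojective if and only if it has finitely many ideals, its simple subquotients are elementary or $KK$-semiprojective Kirchberg algebras, and no subquotient of $\A^\dagger$ is Morita equivalent to $\BK^\dagger$. Under the UCT, this settles the question for finite nuclear dimension and real rank zero, and for nuclear $\mathcal Z$-stable \csa{}s; see Corollaries~\ref{c:rrzero} and~\ref{c:zstable}. The assumption on simple subquotients is needed only because we do not know whether a simple nuclear \csa{} that is neither purely infinite nor quasidiagonal can be semiprojective, even up to Morita equivalence. We also determine which hereditary \cssa{}s with an approximate unit of projections inherit semiprojectivity from an arbitrary nuclear \csa{}; see Corollary~\ref{c:hereditary}.

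The proofs rest on a Morita invariant form of semiprojectivity, in which one lifts bimodules rather than \shom{}s. It agrees with the usual notion for unital \csa{}s, and it has a version relative to an ideal that satisfies excision. This lets us work through an ideal lattice one step at a time. Two ideas of Enders are important to us: extending a lifting problem from an ideal to the whole algebra~\cite{End17}, and lifting asymptotic unitary equivalences~\cite{End15}. Other borrowed ideas are credited where they are used.

\section{Definitions and preliminaries}

Apart from products, sequence algebras, multiplier algebras and the like, all \csa{}s are separable, and all Hilbert modules are countably generated. We write $\A^+$ for $\A$ with a new unit adjoined. The minimal unitization $\A^\dagger$ is $\A$ if $\A$ is unital and $\A^+$ otherwise.

For a positive element $a\in\A$ we put $\her(a)=\overline{a\A a}$, and $\precsim$ denotes Cuntz subequivalence. We use two standard facts, for which we refer to~\cite{KR00}. If $a\precsim b$ and $g\geq0$ is a continuous function vanishing near $0$, then there is an $x$ with $x^*x=g(a)$ and $xx^*\in\her(b)$. And if $b$ is a properly infinite projection, or a strictly positive element of a stable \cssa{}, then $a\precsim b$ for all positive $a$ in the ideal generated by $b$.

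\begin{definition}
A \emph{subquotient} of $\A$ is a \csa{} $\J/\I$, where $\I\subset\J$ are ideals in $\A$. A \csa{} is \emph{elementary} if it is isomorphic to $\BK$ or to some $\Mat_n$. An ideal is \emph{compact} if its primitive ideal space is compact, or equivalently, if it is not the closure of the union of a strictly increasing sequence of ideals.
\end{definition}

An ideal with a full projection is compact. If $h$ is a full positive element of a compact ideal $\I$, then $(h-\epsilon)_+$ is full in $\I$ for some $\epsilon>0$. Hence every \shom{} $\phi$ defined on $\I$ satisfies
\begin{equation}\label{eq:gap}
\phi(\I)=0\qquad\text{or}\qquad\|\phi(h)\|>\epsilon .
\end{equation}
In particular, homotopic \shom{}s vanish on the same compact ideals.

\begin{definition}
A \emph{surjective system} $(\B_n)$ is an inductive sequence of \csa{}s with surjective connecting maps. Its limit is denoted by $\B_\infty$. A \csa{} $\A$ is \emph{semiprojective} if, for every surjective system, every \shom{} $\A\to\B_\infty$ lifts to some $\B_n$. Following~\cite{Dad09}, $\A$ is \emph{$KK$-semiprojective} if, for every surjective system, every element of $KK(\A,\B_\infty)$ lifts to some $KK(\A,\B_n)$.
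\end{definition}

A \csa{} $\A$ is semiprojective if and only if $\A^+$ is, and \csa{}s of finite graphs are semiprojective. Projections in $\B_\infty$ lift to some $\B_n$. So do partial isometries, and their source and range projections can be prescribed. We also need the following facts from \cite[Theorem~3.1]{Bla85} and~\cite{Bla16}.

\begin{theorem}[Blackadar]\label{t:blackadar}
Let $\A$ be semiprojective.
\begin{enumerate}
\item\label{b:limit} If $\A$ is the closure of an increasing union of \cssa{}s $\A_n$, then for large $n$ there are \shom{}s $\A\to\A_n$ that are homotopic in $\A$ to $\id_\A$ and converge pointwise to $\id_\A$.
\item\label{b:close} If $\phi_n,\psi_n\colon\A\to\CC_n$ are \shom{}s with $\|\phi_n(a)-\psi_n(a)\|\to0$ for all $a\in\A$, then $\phi_n$ and $\psi_n$ are homotopic for large $n$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Enders~\cite{End15}]\label{t:enders}
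A Kirchberg algebra is semiprojective if and only if it is $KK$-semiprojective. If it satisfies the UCT, this happens exactly when its $K$-theory is finitely generated.
\end{theorem}

\begin{remark}\label{r:qd}
A quasidiagonal \csa{} embeds in some $\prod_k\Mat_{d_k}/\bigoplus_k\Mat_{d_k}$. Dividing its preimage in $\prod_k\Mat_{d_k}$ by the ideals $\bigoplus_{k<n}\Mat_{d_k}$ exhibits it as the limit of a surjective system of residually finite-dimensional \csa{}s. So a \shom{} from a semiprojective \csa{} to a quasidiagonal one factors through a residually finite-dimensional one. In particular, $\BK^\dagger$ is not semiprojective.
\end{remark}

Finally, we recall Kasparov's absorption theorem~\cite{Kas80}. For the last assertion, see~\cite{Tho01}.

\begin{theorem}[Kasparov]\label{t:kasparov}
Let $\Q$ and $\D$ be \csa{}s with $\Q$ nuclear. Let $\lambda$ be a faithful representation of $\Q$ on a separable Hilbert space $H$ whose image contains no nonzero compact operator. Write $\lambda$ also for $\lambda\otimes1\colon\Q\to\BL(H\otimes\D)$.
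\begin{enumerate}
\item\label{k:unital} Assume that $\Q$ and $\lambda$ are unital. If $X$ is a Hilbert $\D$-module and $\sigma\colon\Q\to\BL(X)$ is unital and completely positive, then there is an adjointable isometry $V\colon X\to H\otimes\D$ such that $V^*\lambda(q)V-\sigma(q)$ is compact for all $q\in\Q$.
\item\label{k:nonunital} Assume that $\lambda(\Q)H$ has infinite codimension. Then Busby maps with the same class in $\Ext(\Q,\D)\cong KK(\Q,C_0(\mathbb R)\otimes\D)$ become unitarily equivalent when $\lambda$ is added to both. Every element of $KK(\Q,\D)$ is represented by a Cuntz pair of the form $(\sigma,\lambda)$.
\end{enumerate}
\end{theorem}

\section{Morita semiprojectivity}

A module map $J\colon M\to M'$ that preserves inner products, adjointable or not, induces an injective \shom{} $J_*\colon\BK(M)\to\BK(M')$ by $\theta_{x,y}\mapsto\theta_{Jx,Jy}$. For a closed submodule $M\subset M'$ we use it to regard $\BK(M)$ as a subalgebra of $\BK(M')$. A \csa{} $\I$ that acts on $M'$ by compact operators then acts by elements of $\BK(\I M')$.

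Let $(\B_n)$ be a surjective system and $M$ a Hilbert $\B_n$-module. For $n\leq k\leq\infty$ we put $M_k=M\otimes_{\B_n}\B_k$, which is a quotient of $M$. The algebras $\BK(M_k)$ form a surjective system with limit $\BK(M_\infty)$.

\begin{definition}
By an \emph{$\A$--$\B$-module} we mean a Hilbert $\B$-module $M$ with a \shom{} $\A\to\BK(M)$ for which $\A M=M$. An \emph{isomorphism} of such modules is a unitary that intertwines the actions of $\A$.
\end{definition}

\begin{definition}
Let $\I$ be an ideal in $\A$. The pair $(\A,\I)$ is \emph{Morita semiprojective} if the following holds for every surjective system $(\B_n)$. Given an $\A$--$\B_\infty$-module $M$, an $\I$--$\B_n$-module $N$, and an isomorphism $u\colon N_\infty\to\I M$, there exist a finite $m\geq n$, an $\A$--$\B_m$-module $\widetilde M$, and isomorphisms
\[ N_m\to\I\widetilde M\qquad\text{and}\qquad\widetilde M_\infty\to M \]
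such that the induced map $N_\infty\to\I M$ is $u$. We call $\A$ Morita semiprojective if $(\A,0)$ is.
\end{definition}

Tensoring with an $\A'$--$\A$-imprimitivity bimodule identifies $\A$--$\B$-modules with $\A'$--$\B$-modules. This respects corresponding ideals and commutes with changing $\B$. Hence the property depends only on the Morita equivalence class of the pair. For instance, $\BK$ is Morita semiprojective.

\begin{proposition}\label{p:basic}
Let $\I\subset\J$ be ideals in $\A$.
\begin{enumerate}
\item\label{m:trans} If $(\A,\J)$ and $(\J,\I)$ are Morita semiprojective, then so is $(\A,\I)$.
\item\label{m:unital} If $\A$ is semiprojective, then it is Morita semiprojective. The converse holds when $\A$ is unital.
\item\label{m:quot} If $\I$ is compact, then both properties pass from $\A$ to $\A/\I$.
\end{enumerate}
\end{proposition}
\begin{proof}
For \eqref{m:trans}, lift first $\J M$ and then $M$.

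For \eqref{m:unital}, let $\A$ be semiprojective and embed a given $\A$--$\B_\infty$-module $M$ in $\ell^2(\B_\infty)$. The resulting map $\A\to\B_\infty\otimes\BK$ lifts to some $\B_n\otimes\BK$, and $\widetilde M=\A\,\ell^2(\B_n)$ lifts $M$. Conversely, let $\A$ be unital and Morita semiprojective, and let $\phi\colon\A\to\B_\infty$ be given. Lift $\phi(1)\B_\infty$ to a module $\widetilde M$, whose identity operator is then compact. The isomorphism $\widetilde M_\infty\to\phi(1)\B_\infty$ is a partial isometry in $\BK(\widetilde M_\infty\oplus\B_\infty)$. It lifts to a partial isometry $v$ from $1_{\widetilde M_m}$ to a projection in $\B_m$, and $a\mapsto vav^*$ lifts $\phi$.

For \eqref{m:quot}, note that by \eqref{eq:gap}, a \shom{} into a surjective system that vanishes on $\I$ in the limit does so at a finite stage.
\end{proof}

\begin{lemma}[Excision]\label{l:excision}
Let $\A=\I+\J$ be a sum of two ideals. If $(\J,\I\cap\J)$ is Morita semiprojective, then so is $(\A,\I)$.
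\end{lemma}
\begin{proof}
Put $\LL=\I\cap\J$. Let $M'$ be an $\I$--$\B$-module and $M''$ a $\J$--$\B$-module, with $\LL M'$ and $\LL M''$ identified by a given isomorphism. The algebra $\A$ acts on both through multipliers. We claim that there is an $\A$--$\B$-module $M$ with $\I M=M'$ and $\J M=M''$ that induces the given identification, and that it is unique up to a unique compatible isomorphism.

Any such $M$ is the closure of $M'+M''$ and satisfies
\begin{equation}\label{eq:glue}
\langle ax,by\rangle=\langle x,a^*by\rangle_{M'}\qquad(a\in\I,\ b\in\J,\ x\in M',\ y\in M''),
\end{equation}
which gives uniqueness. For existence, let $(f_k)$ be an approximate unit for $\LL$ that is quasicentral in $\A$. Then $a^*f_k^2b\to a^*b$ for $a\in\I$ and $b\in\J$. So $\langle x,y\rangle=\lim_k\langle f_kx,f_ky\rangle$ exists for $x\in M'$ and $y\in M''$, and satisfies \eqref{eq:glue}. The resulting form on $M'\oplus M''$ is positive, as
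\[ \langle x+y,x+y\rangle=\lim_k\bigl(\langle f_kx+f_ky,f_kx+f_ky\rangle+\langle x,(1-f_k^2)x\rangle+\langle y,(1-f_k^2)y\rangle\bigr). \]
Let $M$ be the Hausdorff completion. It contains $M'$ and $M''$, with $\LL M'$ and $\LL M''$ identified as prescribed. By \eqref{eq:glue}, the action of $\I$ through $\BK(M')\subset\BK(M)$ restricts to the given action on $M''$, and symmetrically for $\J$. The two actions therefore combine to a \shom{} $\A\to\BK(M)$, proving the claim.

Now let an $\A$--$\B_\infty$-module $M$ and a lift $N$ of $\I M$ be given. Then $\LL N$ lifts $\LL M$, so at a later stage it extends to a lift of $\J M$. Glue this lift to $N$. By uniqueness, the result is a lift of $M$ as required.
\end{proof}

For semiprojective \csa{}s, the first part of the next lemma is due to Dadarlat~\cite{Dad09}.

\begin{lemma}\label{l:obstructions}
Let $\Q$ be Morita semiprojective.
\begin{enumerate}
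\item\label{o:kk} If $\Q$ is nuclear, then it is $KK$-semiprojective.
\item\label{o:qd} If $\Q$ is simple and quasidiagonal, then it is elementary.
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{o:kk}, represent $x\in KK(\Q,\B_\infty)$ by a Cuntz pair $(\sigma,\lambda)$ as in Theorem~\ref{t:kasparov}\eqref{k:nonunital}. The algebras
\[ \G_k=\{(T,q)\in\Mul(\BK\otimes\B_k)\oplus\Q\mid T-\lambda(q)\in\BK\otimes\B_k\} \]
are extensions of $\Q$ by $\BK\otimes\B_k$, split by $(\lambda,\id)$, and they form a surjective system with limit $\G_\infty$. The $\Q$--$\G_\infty$-module defined by $(\sigma,\id)$ lifts to some $\G_n$. With the zero operator, the lift is a Kasparov module whose class $y$ lifts $[(\sigma,\id)]$. The element $y-[(\lambda,\id)]$ vanishes in $KK(\Q,\Q)$. By split exactness it comes from an element of $KK(\Q,\B_n)$, and this element lifts $x$.

For \eqref{o:qd}, write $\Q=\B_\infty$ as in Remark~\ref{r:qd} and lift the $\Q$--$\Q$-module $\Q$ to a $\Q$--$\B_n$-module $\widetilde M$. For some representation of $\B_n$ on $\C^d$, the Hilbert space $\widetilde M\otimes_{\B_n}\C^d$ is nonzero. The simple \csa{} $\Q$ acts on it nondegenerately by compact operators, so $\Q$ is elementary.
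\end{proof}

\section{Ideals and corners of semiprojective $C^*$-algebras}

Enders showed in~\cite{End17} that ideals of finite codimension inherit semiprojectivity, and he pointed out that the issue for more general ideals is to lift a Busby map. Up to Morita equivalence, it is enough to lift its $KK$-class.

\begin{proposition}\label{p:ideals}
Let $\I\subset\J$ be ideals in $\A$, and assume that $\A/\J$ is nuclear and $KK$-semiprojective. If $(\A,\I)$ is Morita semiprojective, then so is $(\J,\I)$.
\end{proposition}
\begin{proof}
Let $\pi\colon\A\to\Q=\A/\J$ be the quotient map. Let $M$ be a $\J$--$\B_\infty$-module and $N$ a lift of $\I M$ to $\B_n$. We may replace each $\B_k$ by $\BK\otimes\B_k$. Then $M$ is a direct summand of $\B_\infty$ by Kasparov's stabilization theorem. The action of $\A$ on $M$ through $\Mul(\J)$ thus gives a \shom{} $\phi\colon\A\to\Mul(\B_\infty)$ with
\begin{equation}\label{eq:phi}
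\phi(\J)\subset\B_\infty\qquad\text{and}\qquad\phi(\J)\B_\infty\cong M.
\end{equation}
It induces a Busby map $\tau\colon\Q\to\Mul(\B_\infty)/\B_\infty$.

Apply $KK$-semiprojectivity to the suspended system. After increasing $n$, we obtain a Busby map $\tau_n\colon\Q\to\Mul(\B_n)/\B_n$, with images $\tau_k$ at the later stages, such that $\tau_\infty$ and $\tau$ have the same class in $\Ext(\Q,\B_\infty)$. With $\lambda$ as in Theorem~\ref{t:kasparov}\eqref{k:nonunital}, replace $\tau_n$ by $\tau_n\oplus\lambda$ and $\phi$ by a suitable unitary conjugate of $\phi\oplus\lambda\pi$. This preserves \eqref{eq:phi} and achieves $\tau=\tau_\infty$.

For $n\leq k\leq\infty$, put
\[ \E_k=\{(T,q)\in\Mul(\B_k)\oplus\Q\mid T+\B_k=\tau_k(q)\}. \]
These are extensions of $\Q$ by $\B_k$, so they form a surjective system with limit $\E_\infty$. The map $(\phi,\pi)\colon\A\to\E_\infty$ defines an $\A$--$\E_\infty$-module $M'=\A\E_\infty$ with $\J M'\cong M$. Regard $N$ as a Hilbert $\E_n$-module. By assumption, $M'$ has a lift $\widetilde M'$ over some $\E_m$ that extends $N_m$. The ideal $\J$ acts as zero on $\widetilde M'\otimes_{\E_m}\Q\cong M'\otimes_{\E_\infty}\Q$, so the inner product on $\J\widetilde M'$ takes values in $\B_m$. Hence $\J\widetilde M'$ is the required lift of $M$.
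\end{proof}

\begin{theorem}\label{t:corners}
Let $\A$ be a semiprojective \csa{}.
\begin{enumerate}
\item\label{c:ideal} If $\I\subset\J$ are compact ideals in $\A$ and $\A/\J$ is nuclear, then $\J/\I$ is Morita semiprojective.
\item\label{c:corner} If $\A$ is nuclear, then $p(\A\otimes\BK)p$ is semiprojective for every projection $p$ in $\A\otimes\BK$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{p:basic} and Lemma~\ref{l:obstructions}\eqref{o:kk}, $\A/\J$ is $KK$-semiprojective. So $\J$ is Morita semiprojective by Proposition~\ref{p:ideals}, and then so is $\J/\I$ by Proposition~\ref{p:basic}\eqref{m:quot}. The corner in \eqref{c:corner} is unital and Morita equivalent to a compact ideal in $\A$, so it is semiprojective by \eqref{c:ideal} and Proposition~\ref{p:basic}\eqref{m:unital}.
\end{proof}

We turn to the size of the ideal lattice. We use Blanchard's theorem~\cite{Bln97}: a unital separable continuous field of nuclear \csa{}s over a compact metrizable space $\Omega$ has a unital $C(\Omega)$-linear embedding in $C(\Omega,\Ot)$.

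\begin{lemma}\label{l:kernels}
Let $\A$ be unital, nuclear and semiprojective. Let $\I_n$, $n\in\N\cup\{\infty\}$, be proper ideals with $\|a+\I_n\|\to\|a+\I_\infty\|$ for all $a\in\A$. Then there are \shom{}s $\phi_n\colon\A\to\Ot$ with kernels $\I_n$ such that $\phi_n$ is homotopic to $\phi_\infty$ for large $n$.
\end{lemma}
\begin{proof}
The sections $n\mapsto a+\I_n$ generate a continuous field over $\N\cup\{\infty\}$ with fibres $\A/\I_n$. Blanchard's embedding is injective on each fibre, so it gives \shom{}s $\phi_n$ with kernels $\I_n$ that converge pointwise to $\phi_\infty$. Now apply Theorem~\ref{t:blackadar}\eqref{b:close}.
\end{proof}

The second half of the next proof adapts Voiculescu's argument that cones are quasidiagonal~\cite{Voi91}.

\begin{theorem}\label{t:finite}
Let $\A$ be nuclear and semiprojective. Then $\A$ has finitely many compact ideals, and every other ideal in $\A$ has a subquotient Morita equivalent to $C([0,1])$.
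\end{theorem}
\begin{proof}
We may assume that $\A$ is unital. Suppose that $(\I_n)$ is an infinite sequence of distinct proper compact ideals. Along a subsequence, the seminorms $\|a+\I_n\|$ converge pointwise to a $C^*$-seminorm, which is the quotient norm of a proper ideal. By Lemma~\ref{l:kernels}, two distinct ideals in the sequence are kernels of homotopic \shom{}s. This is impossible, since homotopic \shom{}s vanish on the same compact ideals.

Let $\J$ be an ideal that is not compact, and write it as the closure of a strictly increasing union of ideals. Lemma~\ref{l:kernels} provides a homotopy $\phi\colon\A\to C([0,1],\Ot)$ with $\phi(\J)\neq0$ whose value at $0$ vanishes on $\J$. Represent $\Ot$ unitally on a separable Hilbert space, and let $(f_k)$ be an approximate unit for $\BK$ that asymptotically commutes with $\Ot$. Put $\CC=C_0((0,1],\BK)$, and consider the surjective system
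\[ \B_n=\Ot+\prod_{k\geq n}\CC, \]
in which $\Ot$ consists of constant sequences of constant functions. Send $g\in C([0,1])$ to the sequence of functions $t\mapsto g(tf_k)$. In $\B_\infty$ this gives a unital embedding of $C([0,1])$ that commutes with $\Ot$. As $\Ot$ is simple and nuclear, we obtain an embedding $\Gamma\colon C([0,1],\Ot)\to\B_\infty$. Its composite with the quotient map $\B_\infty\to\Ot$ is evaluation at $0$. A lift of $\Gamma\phi$ to $\B_n$ therefore maps $\J$ onto a nonzero subalgebra of $\prod_{k\geq n}\CC$. So $\J$ has a nonzero quotient that embeds in $\CC$.

This quotient is of type~I, so it contains a nonzero commutative hereditary \cssa{} $C_0(Y)$. It remains to find an arc in $Y$. The embedding of $C_0(Y)$ in $\CC$ is a path of \shom{}s $\rho_t\colon C_0(Y)\to\BK$ with $\rho_0=0$. Let $a\in C_0(Y)$ be strictly positive, and choose a point $t_0$ at which $\|\rho_t(a)\|$ is nonzero and not locally constant. Choose $0<\delta<\|\rho_{t_0}(a)\|$ outside the spectrum of $\rho_{t_0}(a)$. Near $t_0$, the spectral projections of $\rho_t(a)$ for $(\delta,\infty)$ vary continuously, have constant finite rank $d$, and commute with $\rho_t$. The characters occurring in the compressed representations form a nonconstant path in $Y^d/S_d$. It lifts to $Y^d$, because paths lift along the orbit map of a finite group acting on a Hausdorff space \cite[Theorem~II.6.2]{Bre72}. Hence $Y$ contains a nonconstant path, and therefore an arc.
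\end{proof}

\section{Lifting and absorption}

Enders proved in~\cite{End15} that asymptotic unitary equivalences between certain maps into Kirchberg algebras can be lifted, by first shortening the paths involved. The next lemma needs no assumption on the algebras or on the lengths of the paths. It uses the device of running a unitary path along a quasicentral approximate unit, which is familiar from \cite{MT04,PW07}.

\begin{lemma}\label{l:lifting}
Let $\rho\colon\CC\to\CC'$ be a surjective \shom{} of unital \csa{}s, let $\Psi\colon\A\to\CC$ be a \shom{}, and let $\I$ be an ideal in $\A$. Let $(u_t)_{t\geq0}$ be a continuous path of unitaries in $\CC'$ with $u_0=1$. Assume that, as $t\to\infty$, $u_t\rho\Psi(a)u_t^*$ converges for all $a\in\A$ and $u_t\rho\Psi(a)$ converges for all $a\in\I$. Then there are $t_k\to\infty$ and unitary lifts $W_k$ of $u_{t_k}$ such that $W_k\Psi(a)W_k^*$ converges for all $a\in\A$ and $W_k\Psi(a)$ converges for all $a\in\I$.
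\end{lemma}
\begin{proof}
Consider first a unitary path $(v_s)_{s\in[0,1]}$ in $\CC'$ with $v_0=1$, and lift it to a unitary $\tilde v\in C([0,1],\CC)$ with $\tilde v(0)=1$. A quasicentral approximate unit for $\ker\rho$ defines an element $f$ of $\ell^\infty(\CC)/c_0(\CC)$ that commutes with $\CC$. So there is a \shom{}
\[ \Gamma\colon C([0,1],\CC)\to\ell^\infty(\CC)/c_0(\CC),\qquad g\otimes b\mapsto g(1-f)b. \]
It vanishes on $C_0((0,1],\ker\rho)$, whence $\|\Gamma(x)\|\leq\sup_s\|\rho(x(s))\|$ whenever $x(0)=0$. Applying $\rho$ termwise turns the unitary $\Gamma(\tilde v)$ into the constant sequence $v_1$. Thus $\Gamma(\tilde v)$ is represented by a sequence of lifts $y_n$ of $v_1$, and by polar decomposition we may take $y_n$ unitary for large $n$. With $x=[\tilde v,b]$ and $x=(\tilde v-1)b$ we get, for all $b\in\CC$,
\begin{equation}\label{eq:estimates}
\begin{aligned}
\limsup_n\|[y_n,b]\|&\leq\sup_s\|[v_s,\rho(b)]\|,\\
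\limsup_n\|(y_n-1)b\|&\leq\sup_s\|(v_s-1)\rho(b)\|.
\end{aligned}
\end{equation}

Choose increasing finite sets $F_k\subset\Psi(\A)$ and $G_k\subset\Psi(\I)$ with dense unions and $F_0=G_0=\emptyset$. Choose $0=t_0<t_1<\cdots$ tending to infinity such that for $t\geq t_k$, the unitary $v=u_{t_k}^*u_t$ satisfies $\|[v,\rho(b)]\|<2^{-k}$ for $b\in F_k$ and $\|(v-1)\rho(b)\|<2^{-k}$ for $b\in G_k$. By \eqref{eq:estimates}, $u_{t_k}^*u_{t_{k+1}}$ has a unitary lift $w_k$ with $\|[w_k,b]\|<2^{-k}$ for $b\in F_k$ and $\|(w_k-1)b\|<2^{-k}$ for $b\in G_k$. Put $W_k=w_0\cdots w_{k-1}$.
\end{proof}

The second lemma is an absorption result in the tradition of Kirchberg and of Elliott and Kucerovsky~\cite{EK01}; compare also~\cite{Gab24}. The projection $r$ may or may not lie in the ideal, and we shall need both cases.

\begin{lemma}\label{l:absorption}
Let $\A$ be unital, and let $\pi\colon\A\to\Q$ be a surjection onto a nonzero nuclear \csa{}, with kernel $\I$. Let $r\in\A$ be a projection such that $r\precsim a$ for all positive $a\in\A\setminus\I$. Let $\theta\colon\Q\to r\A r$ be a unital \shom{} whose image commutes with a unital copy of $\Ot$ in $r\A r$. Then there is a continuous path of rows $c_t\in\Mat_{1,2}(\A)$, $t\geq0$, with $c_tc_t^*=1$ and $c_t^*c_t=1\oplus r$, such that
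\[ c_t(a\oplus\theta\pi(a))c_t^*\to a\quad(a\in\A),\qquad c_t(a\oplus0)\to(a,0)\quad(a\in\I). \]
\end{lemma}
\begin{proof}
Let $s_1,s_2$ be the generators of the copy of $\Ot$. The elements $o_k=s_2^ks_1$ are isometries in $r\A r$ with orthogonal ranges. Choose a countable set $\Omega$ of pairwise inequivalent pure states on $\Q$ whose GNS representations $(\pi_\omega,\xi_\omega)$ are jointly faithful, and regard them as states on $\A$. Call $y\in\ell^\infty(\A)/c_0(\A)$ an \emph{intertwiner} if $y^*ay=\theta\pi(a)$ for all $a\in\A$. As $\theta\pi$ is multiplicative, this is equivalent to $y^*y=r$ and $ay=y\theta\pi(a)$.

We make the following claim. \emph{Let $(b_n)$ be a bounded sequence of positive elements whose class $b$ commutes with $\A$, and assume that $\omega(b_n)\to0$ for all $\omega\in\Omega$. Then there is an intertwiner $y$ with $by=0$.}

Fix $\omega\in\Omega$. Let $L_\omega$ be its left kernel in $\A$, let $l$ be strictly positive in $L_\omega\cap L_\omega^*$, and put $\epsilon_n=\omega(b_n)+1/n$. The state $\omega$ is nonzero on $a_n=(\epsilon_n-l-b_n)_+$, so $a_n\notin\I$. Hence there is $x_n$ with $x_n^*x_n=r$ and $x_nx_n^*\in\her(a_n)$, and then $\|x_n^*(l+b_n)x_n\|\leq\epsilon_n$. So the class $y_\omega$ of $(x_n)$ satisfies $L_\omega y_\omega=0$ and $by_\omega=0$. By Kadison's transitivity theorem, $\ker\omega=L_\omega^*+L_\omega$, and $\A=L_{\omega'}^*+L_\omega$ when $\omega'\neq\omega$. It follows that
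\[ y_{\omega'}^*ay_\omega=\delta_{\omega,\omega'}\,\omega(a)r\qquad(a\in\A). \]
Let $\Pi$ be the direct sum of countably infinitely many copies of each $\pi_\omega$. On the algebraic direct sum of the representation spaces, define a linear map $\iota$ by sending $\pi_\omega(x)\xi_\omega$ in the $k$th copy to $xy_\omega o_k$. Then
\[ \iota(\xi)^*a\,\iota(\zeta)=\langle\xi,\Pi(a)\zeta\rangle r\qquad\text{and}\qquad b\,\iota(\xi)=0. \]

By nuclearity, $\theta$ is a pointwise limit of composites of unital completely positive maps $\nu\colon\Q\to\Mat_d$ and $\mu\colon\Mat_d\to r\A r$. As a representation of $\Q$, $\Pi$ is faithful and has infinite multiplicity. So by the matrix form of Glimm's lemma \cite[Section~1.7]{BO08}, $\nu\pi$ is a pointwise limit of maps $a\mapsto[\langle\xi_i,\Pi(a)\xi_j\rangle]_{i,j}$ with $\xi_1,\dots,\xi_d$ in the algebraic direct sum. Take $d$ copies $(\xi_j^k)_j$ of such a tuple, supported in disjoint sets of summands. The positive matrix $[\mu(e_{i,j})]$ equals $g^*g$ for some $g\in\Mat_d(r\A r)$, and $y=\sum_{k,j}\iota(\xi_j^k)g_{k,j}$ satisfies
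\[ y^*ay=\mu\bigl([\langle\xi_i,\Pi(a)\xi_j\rangle]_{i,j}\bigr)\qquad\text{and}\qquad by=0. \]
A diagonal argument now proves the claim.

Apply the claim with $b=0$ to get a sequence $(y_n)$ representing an intertwiner. For fixed $n$ and $\omega$ we have $\sum_k\omega(y_no_ko_k^*y_n^*)<\infty$. Replacing $y_n$ by $y_no_{k(n)}$ with $k(n)$ large, we may thus assume that $\omega(y_ny_n^*)\to0$ for all $\omega\in\Omega$. The claim now applies to $b_n=y_ny_n^*+y_{n+1}y_{n+1}^*$. It gives an intertwiner $(y_n')$ with $y_n^*y_n'\to0$ and $y_{n+1}^*y_n'\to0$. Join $y_n$ to $y_n'$, and $y_n'$ to $y_{n+1}$, by paths of the form $\cos(s)y+\sin(s)y'$ with $s\in[0,\pi/2]$. The result is a bounded continuous path $(v_t)$ in $\A$ with
\[ v_t^*v_t\to r\qquad\text{and}\qquad av_t-v_t\theta\pi(a)\to0\quad(a\in\A). \]
Discarding an initial segment and using the polar decomposition of $v_tr$, we may assume that $v_t^*v_t=r$. Put
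\[ c_t=\bigl(1-v_tv_t^*+v_ts_1v_t^*,\ v_ts_2\bigr). \]
The Cuntz relations give $c_tc_t^*=1$ and $c_t^*c_t=1\oplus r$. Since $s_1$ and $s_2$ commute with $\theta$, we have $ac_t-c_t(a\oplus\theta\pi(a))\to0$. Finally, $v_t^*a\to0$ for $a\in\I$, which gives the last assertion.
\end{proof}

\section{Extensions of semiprojective $C^*$-algebras}

One graph \csa{} serves as a tool. Let $E$ be the graph with vertices $v$ and $w$, two loops $f_1,f_2$ at $v$, and one edge $f_3$ from $v$ to the sink $w$. Thus $s_{f_1}^*s_{f_1}=s_{f_2}^*s_{f_2}=p_v$, $s_{f_3}^*s_{f_3}=p_w$, and $p_v=\sum_is_{f_i}s_{f_i}^*$. The algebra $C^*(E)$ is semiprojective, and the isometries $s_{f_1}+p_w$ and $s_{f_2}+s_{f_3}$ generate a unital copy of $\Ot$ in it. Since $p_wC^*(E)p_w=\C p_w$, the space
\[ H=C^*(E)p_w,\qquad\xi^*\zeta=\langle\xi,\zeta\rangle p_w, \]
is a Hilbert space on which $C^*(E)$ acts by multiplication. All nonzero projections in $\Ot$ are equivalent, so there is also a unital \shom{} $C^*(E)\to\Ot$ that is nonzero on $p_w$.

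The next proposition is the core of the paper. We add an infinite-dimensional representation of the quotient to the module that is to be lifted. A rotation splits the sum into a part determined by the ideal and a part that factors through the quotient, and both of these can be lifted. We then shrink the added representation, by a variant of a trick from Kirchberg's existence theorem (see~\cite{Gab24}), and absorb it.

\begin{proposition}\label{p:core}
Let $\A$ be unital, and let $\I$ be a proper compact ideal such that $\A/\I$ is nuclear and semiprojective. Assume that there is a properly infinite projection $r\in\A\otimes\BK$ such that $\I$ lies in the ideal generated by $r$, and $r\precsim a$ for all positive $a\in\A\setminus\I$. Then $(\A,\I)$ is Morita semiprojective.
\end{proposition}
\begin{proof}
Let $\pi\colon\A\to\Q=\A/\I$ be the quotient map. We may assume that $\I\neq0$.

\emph{Step 1: Constructions in $\A$.}
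Since $r\precsim1$, we may take $r\in\A$. Passing to a properly infinite subprojection that is full in $r\A r$ and trivial in $K_0(r\A r)$, we may assume that $r\A r$ contains $\Ot$ unitally~\cite{Cun81}. So there is a unital \shom{} $\eta\colon C^*(E)\to r\A r$ with $\eta(p_w)\sim r$. By Kirchberg's embedding theorem~\cite{KP00}, $\Q\otimes\Ot$ embeds unitally in $\Ot\subset C^*(E)$. Let $\lambda\colon\Q\to C^*(E)$ be the restriction of this embedding, and put $\theta=\eta\lambda$. Let $(c_t)$ be the path that Lemma~\ref{l:absorption} provides for $\theta$.

Choose a positive $h\in\I$ and $\epsilon>0$ such that $h_0=(h-\epsilon)_+$ is full in $\I$. As $h\precsim\eta(p_w)$, there is $z\in\eta(p_w)\I$ with $z^*zh_0=h_0$. Put
\[ \D=\her(h_0),\qquad X=\overline{\A h_0},\qquad Z=H\otimes\D. \]
Then $X$ and $Z$ are Hilbert $\D$-modules, $\A$ acts on $X$ with $\I\cong\BK(X)$, and $\Q$ acts on $Z$ through $\lambda$. The representation of $\Q$ on $H$ extends to $\Ot$, so it is faithful and its image contains no nonzero compact operator. By the Choi--Effros theorem, $\pi$ has a unital completely positive section. Apply Theorem~\ref{t:kasparov}\eqref{k:unital} to this section. It allows us to write $Z=X\oplus Y$ in such a way that the compression of $\lambda\pi(a)$ to $X$ equals $a$ modulo $\BK(X)$. This compression is then multiplicative modulo compact operators, which forces the off-diagonal entries of $\lambda$ to be compact. So if $\lambda_Y$ denotes the compression of $\lambda$ to $Y$, then
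\begin{equation}\label{eq:k}
K(a)=\lambda\pi(a)-\bigl(a\oplus\lambda_Y\pi(a)\bigr)\in\BK(Z)\qquad(a\in\A),
\end{equation}
and $\lambda_Y$ is multiplicative modulo $\BK(Y)$.

\emph{Step 2: Preliminary lifts.}
Let $M$ be an $\A$--$\B_\infty$-module, and let $N$ be an $\I$--$\B_n$-module with $N_\infty$ identified with $\I M$. We increase $n$ whenever necessary. The semiprojective algebra $C^*(E)\oplus\C$ acts unitally on $M$ through $\eta$ and $1-r$. So there are a Hilbert $\B_n$-module $L$, with $\BK(L)$ unital and $L_\infty=M$, and a lift $\tilde\eta\colon C^*(E)\to\BK(L)$ of $\eta$.

Multiplication by $z$ is a compact operator $N_\infty\to M$. Lift it to $y\in\tilde\eta(p_w)\BK(N,L)$. We may assume that $\|y^*y-z^*z\|\leq\frac12$ on $N$, so that $\frac12h_0^2\leq|yh_0|^2\leq\frac32h_0^2$. The closed range of $|yh_0|$ is therefore $\overline{h_0N}=\D N$. The formula $\tilde z(|yh_0|x)=yh_0x$ defines a module map
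\[ \tilde z\colon\D N\to\tilde\eta(p_w)L \]
that preserves inner products. In the limit it is multiplication by $z$, since $|zh_0|=h_0$.

For a Hilbert $\D$-module $W$ and $n\leq k\leq\infty$, write $W_k=W\otimes_\D\D N_k$. Operators on $W$ act on $W_k$, and compact operators act compactly because $\D$ acts compactly on $\D N_k$. Multiplication identifies $X_k$ with $N_k$, compatibly with the actions of $\A$. Thus $Z_k=N_k\oplus Y_k$, and also $Z_k=H\otimes\D N_k$. Put $P=L\oplus\tilde\eta(1)L$, and define
\[ J\colon L_k\oplus Z_k\to P_k,\qquad J(x',\xi\otimes x)=\bigl(x',\tilde\eta(\xi)\tilde z(x)\bigr). \]
This map preserves inner products, and it intertwines $0\oplus\lambda(q)$ with $0\oplus\tilde\eta\lambda(q)$. So on the \csa{}
\[ \E_k=\{(T,q)\in\BL(L_k\oplus Z_k)\oplus\Q\mid T-(0\oplus\lambda(q))\text{ is compact}\} \]
we obtain a unital \shom{}
\[ \kappa_k\colon\E_k\to\BK(P_k),\qquad\kappa_k(T,q)=J_*\bigl(T-(0\oplus\lambda(q))\bigr)+\bigl(0\oplus\tilde\eta\lambda(q)\bigr). \]
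It satisfies $\kappa_k(T,q)J=JT$ and is compatible with increasing $k$.

\emph{Step 3: A rotation.}
We work on $M\oplus Z_\infty=M\oplus N_\infty\oplus Y_\infty$. Since $N_\infty\subset M$, the module $Z_\infty$ embeds here in two ways, with $N_\infty$ placed in the first or in the second summand. Let $\iota_1$ and $\iota_2$ be the induced maps on compact operators. Put
\begin{align*}
\alpha(a)&=\bigl(a\oplus a\oplus\lambda_Y\pi(a)\bigr)+\iota_2(K(a))=a\oplus\lambda\pi(a),\\
\beta(a)&=\bigl(a\oplus a\oplus\lambda_Y\pi(a)\bigr)+\iota_1(K(a)).
\end{align*}
Let $(e_t)_{t\geq0}$ be a continuous approximate unit for $\I$ that is quasicentral in $\A$, and put
\[ R_t=\begin{pmatrix}(1-e_t^2)^{1/2}&e_t\\-e_t&(1-e_t^2)^{1/2}\end{pmatrix}\oplus1. \]
These are unitaries on $M\oplus N_\infty\oplus Y_\infty$ with $R_t-1$ compact. They asymptotically commute with $a\oplus a\oplus\lambda_Y\pi(a)$. For $x\in N_\infty$ and $x'\in Y_\infty$ we have
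\begin{equation}\label{eq:rotation}
R_t(0,x,x')\to(x,0,x')\qquad\text{and}\qquad R_t^*(0,x,0)\to(-x,0,0).
\end{equation}
The first limit gives $R_t\iota_2(K(a))R_t^*\to\iota_1(K(a))$ in norm. Hence
\begin{equation}\label{eq:alphabeta}
R_t\alpha(a)R_t^*\to\beta(a)\qquad(a\in\A),
\end{equation}
and in particular $\beta$ is a unital \shom{}. It is diagonal for the decomposition $(M\oplus Y_\infty)\oplus N_\infty$. For $a\in\I$ we have $K(a)=-(a\oplus0)$, so the first block of $\beta$ vanishes on $\I$. Consequently
\[ \beta(a)=\chi\pi(a)\oplus a \]
for a unital \shom{} $\chi\colon\Q\to\BL(M\oplus Y_\infty)$. The difference $\chi(q)-(0\oplus\lambda_Y(q))$ is compact.

\emph{Step 4: Lifting the rotated action.}
The algebras
\[ \G_k=\{(T,q)\in\BL(L_k\oplus Y_k)\oplus\Q\mid T-(0\oplus\lambda_Y(q))\text{ is compact}\} \]
are extensions of $\Q$ by $\BK(L_k\oplus Y_k)$, and they form a surjective system with limit $\G_\infty$. Since $\Q$ is semiprojective, $(\chi,\id)$ has a unital lift to $\G_n$, necessarily of the form $(\tilde\chi,\id)$. Put $\tilde\beta(a)=\tilde\chi\pi(a)\oplus a$ on $(L_n\oplus Y_n)\oplus N_n=L_n\oplus Z_n$. By \eqref{eq:k}, $(\tilde\beta(a),\pi(a))\in\E_n$, so we can define a unital \shom{}
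\[ \Psi\colon\A\to\BK(P_n),\qquad\Psi(a)=\kappa_n(\tilde\beta(a),\pi(a)). \]
Let $j\colon N_n\to P_n$ be the restriction of $J$ to the summand $N_n$ of $Z_n$. For $a\in\I$ we have $\Psi(a)=j_*(a)$. Hence $j$ is an isomorphism of $\I$--$\B_n$-modules from $N_n$ onto $\Psi(\I)P_n$.

\emph{Step 5: Correcting the lift.}
We have $P_\infty=M\oplus rM$ and $\kappa_\infty(\alpha(a),\pi(a))=a\oplus\theta\pi(a)$. Let $\Psi_\infty$ be the image of $\Psi$ in the limit, and consider the continuous path of unitaries
\[ w_t=-c_t\,\kappa_\infty(R_t,1)^*\colon P_\infty\to M. \]
By \eqref{eq:rotation}, \eqref{eq:alphabeta} and Lemma~\ref{l:absorption},
\[ w_t\Psi_\infty(a)w_t^*\to a\quad(a\in\A),\qquad w_tj(x)\to x\quad(x\in N_\infty). \]
For $a\in\I$ we have $\Psi_\infty(a)\in\BK(j(N_\infty))$, so $w_t\Psi_\infty(a)$ converges in norm. Lemma~\ref{l:lifting} thus applies to $u_t=w_0^*w_t$ and the surjection $\BK(P_n)\to\BK(P_\infty)$. With the resulting unitaries $W_k$, define
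\[ \Phi(a)=\lim_kW_k\Psi(a)W_k^*\quad(a\in\A),\qquad Ux=\lim_kW_kx\quad(x\in\Psi(\I)P_n). \]
The map $U$ preserves inner products and intertwines $\Psi$ with $\Phi$. Its range is $\Phi(\I)P_n$, because $\Phi(a)x=U(\lim_k\Psi(a)W_k^*x)$ for $a\in\I$ and $x\in P_n$.

Let $\widetilde M$ be $P_n$ with the action $\Phi$. Then $Uj\colon N_n\to\I\widetilde M$ and $w_0\colon\widetilde M_\infty\to M$ are isomorphisms. The induced map $N_\infty\to\I M$ sends $x$ to $\lim_kw_{t_k}j(x)=x$, as required.
\end{proof}

\begin{corollary}\label{c:stablepair}
If $\I$ is stable and contains a full properly infinite projection, then $(\I^+,\I)$ is Morita semiprojective.
\end{corollary}
\begin{proof}
Let $r$ be such a projection, and choose isometries $v_k\in\Mul(\I)$ with $xv_k\to0$ for all $x\in\I$. For positive $a\in\I^+\setminus\I$, the elements $rv_k^*av_kr$ converge to a nonzero multiple of $r$. So $r\precsim a$, and Proposition~\ref{p:core} applies.
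\end{proof}

To produce properly infinite projections we use the scaling elements of~\cite{BC82}, much as in~\cite{PR07}.

\begin{lemma}\label{l:scaling}
Let $\I$ be stable, let $h\in\I$ be positive, and let $\delta>0$. Assume that $\her((h-\delta)_+)$ contains orthogonal positive elements $a_1,a_2$ such that $b\precsim a_1$ and $b\precsim a_2$ for all positive $b\in\I$. Then $\I$ contains a full properly infinite projection.
\end{lemma}
\begin{proof}
Let $g$ be a continuous function with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[\delta,\infty)$. Choose $x$ with $x^*x=g(h)$ and $xx^*\in\her(a_1)$. Since $1-g(h)$ annihilates $a_1$ and $a_2$, the element $v=x+(1-g(h))^{1/2}$ is an isometry in $\I^+$ with $a_2v=0$. The projection $r=1-vv^*$ lies in $\I$, and $a_2\precsim r$. So $b\precsim r$ for all positive $b\in\I$. As $\I$ is stable, $r$ is full and properly infinite.
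\end{proof}

\begin{proposition}\label{p:stable}
A nonzero stable semiprojective \csa{} $\I$ contains a full properly infinite projection.
\end{proposition}
\begin{proof}
Suppose that $\I$ is the closure of a strictly increasing union of ideals $\I_n$. The quotient maps $\I\to\I/\I_n$ tend to zero pointwise, so one of them is null-homotopic by Theorem~\ref{t:blackadar}\eqref{b:close}. This gives a nonzero \shom{} from $\I$ to a cone, and cones are quasidiagonal~\cite{Voi91}. By Remark~\ref{r:qd}, $\I$ then has a nonzero finite-dimensional representation, contrary to stability. So $\I$ is compact.

Let $h\in\I$ be strictly positive. By Theorem~\ref{t:blackadar}\eqref{b:limit}, $\id_\I$ is homotopic to an endomorphism $\alpha$ with image in some $\her((h-\delta)_+)$. By \eqref{eq:gap}, the composite of $\alpha$ with a nonzero quotient map is nonzero, so $\alpha(\I)$ is full in $\I$. Being stable, $\alpha(\I)$ contains two orthogonal stable \cssa{}s that are full in $\I$. Apply Lemma~\ref{l:scaling} to strictly positive elements of these.
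\end{proof}

\begin{definition}
Let $0\to\I\to\A\to\Q\to0$ be an extension with $\I$ nonzero and stable and $\Q$ nuclear. We call it \emph{absorbing} if for all $a\in\A^\dagger\setminus\I$, the algebra $\overline{a\I a^*}$ contains a stable \cssa{} that is full in $\I$.
\end{definition}

By \cite{EK01,Gab16}, this says that the extension absorbs all trivial extensions, or all strongly unital trivial extensions when $\A$ is unital.

\begin{theorem}\label{t:extensions}
Let $0\to\I\to\A\to\Q\to0$ be an absorbing extension with $\Q$ nuclear. Then the following are equivalent:
\begin{enumerate}
\item\label{e:ends} $\I$ and $\Q$ are semiprojective.
\item\label{e:middle} $\A$ is semiprojective, and $\I$ contains a full properly infinite projection.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume \eqref{e:ends}. By Proposition~\ref{p:stable}, $\I$ contains a full properly infinite projection $r$. Since the extension is absorbing, $r\precsim a$ for all positive $a\in\A^\dagger\setminus\I$. The quotient $\A^\dagger/\I$ is $\Q$ or $\Q^+$, so $(\A^\dagger,\I)$ is Morita semiprojective by Proposition~\ref{p:core}. By Proposition~\ref{p:basic}, $\A^\dagger$ is semiprojective, and hence so is $\A$.

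Assume \eqref{e:middle}. Then $\I$ is compact. So $\Q$ is semiprojective by Proposition~\ref{p:basic}\eqref{m:quot}, and $\I$ is Morita semiprojective by Theorem~\ref{t:corners}. By Corollary~\ref{c:stablepair} and Proposition~\ref{p:basic}, $\I^+$ is semiprojective, and hence so is $\I$.
\end{proof}

\begin{example}
The Toeplitz extension shows that the projection in \eqref{e:middle} is needed. Absorption is needed too, by the following variant of the examples in~\cite{EK17}. With $E$ as above, $\I=C^*(E)\otimes\BK$ is semiprojective by Corollary~\ref{c:stablepair} and Proposition~\ref{p:basic}. Put $q=p_w\otimes1\in\Mul(\I)$ and $\A=\I+\C q$. Then $\A/\I\cong\C$ and $q\A q\cong\BK^\dagger$, so $\A$ is not semiprojective by Theorem~\ref{t:corners}.
\end{example}

\section{Semiprojectivity and simple subquotients}

\begin{definition}
A nonzero \csa{} $\J$ is \emph{local} if it has a largest proper ideal. We denote this ideal by $\J^-$.
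\end{definition}

\begin{lemma}\label{l:local}
Let $\A$ have finitely many ideals. Then $\A$ has a subquotient Morita equivalent to $\BK^\dagger$ if and only if it has a local ideal $\J$ such that $\J/\J^-$ is elementary and $\J^-$ has an elementary quotient.
\end{lemma}
\begin{proof}
Given such a subquotient $\I_2/\I_1$, let $\J$ be minimal among the ideals in $\I_2$ that map onto it. The preimage in $\J$ of the elementary ideal of $\I_2/\I_1$ contains every proper ideal of $\J$, so $\J$ is as required.

Conversely, let $\J$ be given. After passing to a quotient, $\J^-$ is elementary. A minimal projection in $\J/\J^-$ then lifts to a projection $q\in\J$, which is full, and $q\J q=\C q+q\J^-q$. Since $q\J q$ is local, its nonzero elementary ideal $q\J^-q$ is not a direct summand, and so it is not unital. Hence $q\J q\cong\BK^\dagger$.
\end{proof}

\begin{lemma}\label{l:infinite}
Let $\I$ be a nonzero stable \csa{} with finitely many ideals. Assume that its simple subquotients are elementary or purely infinite, and that it has no elementary quotient. Then $b\precsim a$ for all positive $a,b\in\I$ with $a$ full, and $\I$ contains a full properly infinite projection.
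\end{lemma}
\begin{proof}
The quotient of $\I$ by the intersection of its maximal ideals is a finite direct sum of purely infinite simple \csa{}s, and an element of $\I$ is full exactly when its image there is full. Orthogonal positive elements lift. So for every full positive $a$, the algebra $\her(a)$ contains orthogonal full positive elements $a_1,a_2$.

We prove that $b\precsim a$ by induction on the number of ideals. Let $\LL$ be a minimal nonzero ideal. We claim that $c\precsim a_2$ for all positive $c\in\LL$. The algebra $\her(a_2)\cap\LL$ is nonzero, which settles the case where $\LL$ is purely infinite. If $\LL$ is elementary, it suffices that $\her(a_2)\cap\LL$ is infinite-dimensional. And otherwise it would be a direct summand of $\her(a_2)$, giving $\I$ an elementary quotient.

By induction, or trivially if $\LL=\I$, we have $b\precsim a_1$ modulo $\LL$. So for $\epsilon>0$ there are $x\in\I$ and a positive $c\in\LL$ with $b\leq xa_1x^*+c+\epsilon1$. Then
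\[ (b-\epsilon)_+\precsim a_1\oplus c\precsim a_1\oplus a_2\precsim a, \]
and hence $b\precsim a$. For the last assertion, choose $h$ and $\delta>0$ with $(h-\delta)_+$ full, and apply Lemma~\ref{l:scaling}.
\end{proof}

\begin{theorem}\label{t:main}
Let $\A$ be a separable nuclear \csa{} with no subquotient Morita equivalent to $C([0,1])$. Assume that every simple subquotient of $\A$ is purely infinite or quasidiagonal. Then $\A$ is semiprojective if and only if the following hold:
\begin{enumerate}
\item\label{main:1} $\A$ has finitely many ideals.
\item\label{main:2} Every simple subquotient of $\A$ is elementary or a $KK$-semiprojective Kirchberg algebra.
\item\label{main:3} No subquotient of $\A^\dagger$ is Morita equivalent to $\BK^\dagger$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume that $\A$ is semiprojective. Theorem~\ref{t:finite} gives \eqref{main:1}. All ideals in $\A^\dagger$ are then compact, so all subquotients of $\A^\dagger$ are Morita semiprojective by Theorem~\ref{t:corners}. Lemma~\ref{l:obstructions} gives \eqref{main:2}. And \eqref{main:3} follows from Proposition~\ref{p:basic}\eqref{m:unital}, as $\BK^\dagger$ is unital and not semiprojective.

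Assume \eqref{main:1}--\eqref{main:3}. We first show that $(\J,\J^-)$ is Morita semiprojective for every local ideal $\J$ in $\A^\dagger\otimes\BK$.

Suppose that $\J/\J^-$ is purely infinite. By Lemma~\ref{l:infinite}, $\J$ contains a full properly infinite projection $r$, and $r\precsim a$ for all positive $a\in\J\setminus\J^-$. The quotient $r\J r/r\J^-r$ is semiprojective by Theorem~\ref{t:enders}. So Proposition~\ref{p:core} applies to the pair $(r\J r,r\J^-r)$, which is Morita equivalent to $(\J,\J^-)$.

Suppose that $\J/\J^-$ is elementary. If $\J^-=0$, then $\J\cong\BK$ is Morita semiprojective. Otherwise Lemma~\ref{l:infinite} applies to $\J^-$, by \eqref{main:3} and Lemma~\ref{l:local}. Let $c\in\J$ be a positive lift of a minimal projection in $\J/\J^-$, let $b$ be strictly positive in $\J^-$, and put
\[ \CC=\her(c\oplus b)\subset\Mat_2(\J),\qquad\I=\CC\cap\Mat_2(\J^-). \]
Then $(\CC,\I)$ is Morita equivalent to $(\J,\J^-)$, and $\CC^+/\I\cong\C^2$.

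Let $a\in\CC^+\setminus\I$ be positive. We claim that the ideal $\LL$ generated by $a$ contains $\I$. If $a\in\CC$, then $\LL=\CC$, because $\I$ is the largest proper ideal in $\CC$. If $a\notin\CC$, then $\CC$ maps onto the unital algebra $\CC^+/\LL$. The subalgebra $0\oplus\J^-$ is the corner of $\CC$ given by a multiplier projection, so its image in $\CC^+/\LL$ is unital. That image is also stable, so it is zero. As $0\oplus\J^-$ is full in $\I$, the claim follows.

Thus $\her(a)\cap\I$ is full in $\I$. By Lemma~\ref{l:infinite}, $\I\otimes\BK\cong\J^-$ contains a full properly infinite projection $r$, and $r\precsim a$ for all such $a$. By Proposition~\ref{p:core}, $(\CC^+,\I)$ is Morita semiprojective. By Proposition~\ref{p:ideals}, so is $(\CC,\I)$, and hence so is $(\J,\J^-)$.

Now let $0=\I_0\subset\cdots\subset\I_l=\A^\dagger\otimes\BK$ be a composition series with simple factors. For each $i\geq1$, let $\J$ be minimal among the ideals contained in $\I_i$ but not in $\I_{i-1}$. Then $\J$ is local, $\J^-=\J\cap\I_{i-1}$, and $\J+\I_{i-1}=\I_i$. By Lemma~\ref{l:excision}, $(\I_i,\I_{i-1})$ is Morita semiprojective. Proposition~\ref{p:basic} shows that $\A^\dagger$ is Morita semiprojective, and therefore semiprojective. Hence $\A$ is semiprojective.
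\end{proof}

\begin{remark}
Conditions \eqref{main:1}--\eqref{main:3} imply the other hypotheses of the theorem, so they are sufficient for any separable \csa{}. The assumption on simple subquotients was used only for the necessity of \eqref{main:2}. Subquotients Morita equivalent to $C([0,1])$ have to be excluded, as $C([0,1])$ itself and the Toeplitz algebra show.
\end{remark}

A simple \csa{} without nonzero densely defined traces is purely infinite if it has finite nuclear dimension~\cite{WZ10}, or if it is nuclear and $\mathcal Z$-stable~\cite{Ror04}. A simple nuclear \csa{} that has such a trace and satisfies the UCT is quasidiagonal. Indeed, it is stably isomorphic to a \csa{} with a faithful tracial state, and that algebra is quasidiagonal by~\cite{TWW17}. Real rank zero and $\mathcal Z$-stability pass to subquotients and are Morita invariant, and $C([0,1])$ has neither property. So Theorems~\ref{t:enders} and~\ref{t:main} give the following corollaries.

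\begin{corollary}\label{c:rrzero}
Let $\A$ be a separable \csa{} of finite nuclear dimension whose simple subquotients satisfy the UCT. Assume that $\A$ has real rank zero or finitely many ideals. Then $\A$ is semiprojective if and only if it has finitely many ideals, each simple subquotient is elementary or purely infinite with finitely generated $K$-theory, and no subquotient of $\A^\dagger$ is Morita equivalent to $\BK^\dagger$.
\end{corollary}

\begin{corollary}\label{c:zstable}
Let $\A$ be a separable nuclear $\mathcal Z$-stable \csa{} whose simple subquotients satisfy the UCT. Then $\A$ is semiprojective if and only if it has finitely many ideals and each simple subquotient is purely infinite with finitely generated $K$-theory.
\end{corollary}
\begin{proof}
A $\mathcal Z$-stable \csa{} has no elementary subquotient, so condition \eqref{main:3} of Theorem~\ref{t:main} holds automatically.
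\end{proof}

\begin{example}
Let $\Q$ be a unital UCT Kirchberg algebra with finitely generated $K$-theory. By Theorem~\ref{t:main}, the middle term of every unital extension $0\to\BK\to\A\to\Q\to0$ is semiprojective. If $K_1(\Q)$ has torsion, then $\A$ is not Morita equivalent to a graph \csa{}. In the other direction, no separable nuclear \csa{} of real rank zero is semiprojective if it has a subquotient Morita equivalent to an infinite-dimensional UHF algebra or to an irrational rotation algebra. This follows from Theorems~\ref{t:corners} and~\ref{t:finite} and Lemma~\ref{l:obstructions}\eqref{o:qd}.
\end{example}

\section{Hereditary $C^*$-subalgebras of semiprojective $C^*$-algebras}

As in~\cite{AGR20}, we say that a \csa{} with a countable approximate unit of projections is \emph{\spu{}}. For these algebras we can say exactly how semiprojectivity differs from Morita semiprojectivity. The case of the stabilization of a unital \csa{} goes back to~\cite{Bla04}.

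\begin{theorem}\label{t:spu}
Let $\B$ be a nonunital \spu{} \csa{}. Then the following are equivalent:
\begin{enumerate}
\item\label{s:1} $\B$ is semiprojective.
\item\label{s:2} $\B$ is Morita semiprojective, and there is a projection $e\in\B$ such that $(1-e)\B(1-e)$ is stable and contains a full properly infinite projection.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume \eqref{s:2}. Put $\T=(1-e)\B(1-e)$, and let $\J$ be the ideal in $\B^+$ generated by $1-e$. The pair $(\J,\J\cap\B)$ is Morita equivalent to $(\T^+,\T)$. By Corollary~\ref{c:stablepair} and Lemma~\ref{l:excision}, $(\B^+,\B)$ is Morita semiprojective. So $\B^+$ is semiprojective by Proposition~\ref{p:basic}, and \eqref{s:1} follows.

Assume \eqref{s:1}, and let $(e_n)$ be an increasing approximate unit of projections. By Theorem~\ref{t:blackadar}\eqref{b:limit}, $\id_\B$ is homotopic to an endomorphism $\alpha$ with image in some $e_n\B e_n$. Put $e=e_n$ and $\T=(1-e)\B(1-e)$. For $m\geq n$ we have $e_m-e\leq1-\alpha(e_m)$, and $1-\alpha(e_m)$ is unitarily equivalent to $1-e_m$ in $\B^+$. So $e_m-e$ is equivalent to a projection in $\T$ orthogonal to it. Every projection in $\T$ is unitarily equivalent to a subprojection of some $e_m-e$, and therefore has the same property. For \spu{} \csa{}s this property characterizes stability \cite[Theorem~3.3]{HR98}, so $\T$ is stable.

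Next, choose an endomorphism $\alpha'$ homotopic to $\id_\B$ with $\|\alpha'(e)-e\|<1$ and with image in $e_l\B e_l$ for some $l\geq n$. Every projection $p\in\T$ satisfies
\[ p\sim\alpha'(p)\leq e_l-\alpha'(e)\sim e_l-e. \]
Since $\T$ is stable and \spu{}, $e_l-e$ is full in $\T$ and properly infinite.
\end{proof}

\begin{corollary}\label{c:hereditary}
Let $\A$ be nuclear and semiprojective, and let $\B$ be a \spu{} hereditary \cssa{} of $\A\otimes\BK$. Then $\B$ is semiprojective if and only if it is unital or has a projection $e$ such that $(1-e)\B(1-e)$ is stable and contains a full properly infinite projection.
\end{corollary}
\begin{proof}
Either condition implies that $\B$ has a full projection $p$, and $p\B p$ is semiprojective by Theorem~\ref{t:corners}. So $\B$ is Morita semiprojective. Both directions now follow from Theorem~\ref{t:spu}.
\end{proof}

For the algebras in Theorem~\ref{t:main}, no assumption on approximate units is needed. In the next statement the zero algebra counts as unital.

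\begin{corollary}
Let $\A$ satisfy conditions \eqref{main:1}--\eqref{main:3} of Theorem~\ref{t:main}, and let $\B$ be a hereditary \cssa{} of $\A\otimes\BK$. Then $\B$ has a smallest ideal $\T$ with unital quotient, and $\B$ is semiprojective if and only if $\T$ has no elementary quotient.
\end{corollary}
\begin{proof}
If $\B$ is unital, then $\T=0$ and Theorem~\ref{t:corners} applies. Assume that $\B$ is not unital. Its ideals with unital quotient are the ideals $\LL\cap\B$, where $\LL$ is an ideal in $\B^+$ not contained in $\B$. There are finitely many such $\LL$, and they are closed under intersection, so there is a smallest one, $\J$. It is local with $\J/\J^-\cong\C$ and $\J^-=\J\cap\B=\T$. Every other such $\LL$ is the sum of its proper ideals $\J$ and $\LL\cap\B$, so it is not local.

Since $\B$ is Morita equivalent to an ideal in $\A$, it satisfies \eqref{main:1} and \eqref{main:2} and has no subquotient Morita equivalent to $\BK^\dagger$. By Lemma~\ref{l:local}, it therefore satisfies \eqref{main:3} exactly when $\T$ has no elementary quotient. Now apply Theorem~\ref{t:main}.
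\end{proof}

\begin{thebibliography}{TWW17}

\bibitem[AGR20]{AGR20} S.~E. Arklint, J.~Gabe, and E.~Ruiz, \emph{Hereditary $C^*$-subalgebras of graph $C^*$-algebras}, J. Operator Theory 84 (2020).

\bibitem[BC82]{BC82} B.~Blackadar and J.~Cuntz, \emph{The structure of stable algebraically simple $C^*$-algebras}, Amer. J. Math. 104 (1982).

\bibitem[Bla85]{Bla85} B.~Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. 56 (1985).

\bibitem[Bla04]{Bla04} B.~Blackadar, \emph{Semiprojectivity in simple $C^*$-algebras}, in: Operator algebras and applications, Adv. Stud. Pure Math. 38 (2004).

\bibitem[Bla16]{Bla16} B.~Blackadar, \emph{The homotopy lifting theorem for semiprojective $C^*$-algebras}, Math. Scand. 118 (2016).

\bibitem[Bln97]{Bln97} E.~Blanchard, \emph{Subtriviality of continuous fields of nuclear $C^*$-algebras}, J. Reine Angew. Math. 489 (1997).

\bibitem[BO08]{BO08} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

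\bibitem[Bre72]{Bre72} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Cun81]{Cun81} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).

\bibitem[Dad09]{Dad09} M.~Dadarlat, \emph{Continuous fields of $C^*$-algebras over finite dimensional spaces}, Adv. Math. 222 (2009).

\bibitem[EK01]{EK01} G.~A. Elliott and D.~Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. 198 (2001).

\bibitem[EK17]{EK17} S.~Eilers and T.~Katsura, \emph{Semiprojectivity and properly infinite projections in graph $C^*$-algebras}, Adv. Math. 317 (2017).

\bibitem[End15]{End15} D.~Enders, \emph{Semiprojectivity for Kirchberg algebras}, arXiv:1507.06091.

\bibitem[End16]{End16} D.~Enders, \emph{A characterization of semiprojectivity for subhomogeneous $C^*$-algebras}, Doc. Math. 21 (2016).

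\bibitem[End17]{End17} D.~Enders, \emph{Subalgebras of finite codimension in semiprojective $C^*$-algebras}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[Gab16]{Gab16} J.~Gabe, \emph{A note on nonunital absorbing extensions}, Pacific J. Math. 284 (2016).

\bibitem[Gab24]{Gab24} J.~Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).

\bibitem[HR98]{HR98} J.~Hjelmborg and M.~R{\o}rdam, \emph{On stability of $C^*$-algebras}, J. Funct. Anal. 155 (1998).

\bibitem[Kas80]{Kas80} G.~G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).

\bibitem[KP00]{KP00} E.~Kirchberg and N.~C. Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. 525 (2000).

\bibitem[KR00]{KR00} E.~Kirchberg and M.~R{\o}rdam, \emph{Non-simple purely infinite $C^*$-algebras}, Amer. J. Math. 122 (2000).

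\bibitem[MT04]{MT04} V.~Manuilov and K.~Thomsen, \emph{$E$-theory is a special case of $KK$-theory}, Proc. London Math. Soc. 88 (2004).

\bibitem[PR07]{PR07} C.~Pasnicu and M.~R{\o}rdam, \emph{Purely infinite $C^*$-algebras of real rank zero}, J. Reine Angew. Math. 613 (2007).

\bibitem[PW07]{PW07} N.~C. Phillips and N.~Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. 139 (2007).

\bibitem[R{\o}r04]{Ror04} M.~R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem[Spi09]{Spi09} J.~Spielberg, \emph{Semiprojectivity for certain purely infinite $C^*$-algebras}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[ST12]{ST12} A.~P.~W. S{\o}rensen and H.~Thiel, \emph{A characterization of semiprojectivity for commutative $C^*$-algebras}, Proc. London Math. Soc. 105 (2012).

\bibitem[Szy02]{Szy02} W.~Szyma\'nski, \emph{On semiprojectivity of $C^*$-algebras of directed graphs}, Proc. Amer. Math. Soc. 130 (2002).

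\bibitem[Tho01]{Tho01} K.~Thomsen, \emph{On absorbing extensions}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[TWW17]{TWW17} A.~Tikuisis, S.~White, and W.~Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem[Voi91]{Voi91} D.~Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991).

\bibitem[WZ10]{WZ10} W.~Winter and J.~Zacharias, \emph{The nuclear dimension of $C^*$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
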